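# Thompson's groups recover tensor categories: irreducibility, classification and subfactors for Jones's representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jones built unitary representations of Thompson's groups $F$ and $T$ from planar algebras and asked whether they are irreducible. We compute all intertwiners between these representations, for every irreducible unitary planar algebra and every choice of vertex. In particular, every Wysiwyg representation is irreducible. Under a finite-dimensional ergodicity condition, a single representation of $F$ determines the tensor category generated by the vertex. Every unitary fusion category arises in this way. Its Drinfeld centre gives irreducible projective representations of $T$, and its objects give finite-index Jones–Wassermann subfactors generated by subgroups of $F$.

## 1. Introduction

Jones introduced these representations in [J1, J2]. He wanted a field theory, with Thompson's groups in place of the diffeomorphism group, from which the standard invariant of a subfactor, or at least its quantum double, could be recovered. In [J3] he suggested that all the Wysiwyg representations, and perhaps the entire family of [J1, J2], are irreducible.

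### Previous results

* For the quantum $SO(3)$ categories, Jones [J3] proved that the cup vector $\Psi$ generates an irreducible representation, and that this representation determines the loop parameter $d$. Aiello [A] recently proved the same for the through-string vector $\Omega$ when $d\ge2$. Both use weak limits of powers of a group element, computed from the skein relations.
* Some quasi-regular members of the family are irreducible by commensurator computations [GS, NR, AN].
* For the Temperley–Lieb family of [J1], Aiello, Brothier and Conti [ABC] distinguished three equivalence classes. They asked whether these representations are always irreducible and whether there are infinitely many classes.
* Brothier and Wijesena [BW] treat the Pythagorean representations, a different family in which direct sums replace tensor products.

### Setting

A *unitary tensor category* is a strict rigid C\*-tensor category with simple unit, direct sums and subobjects. We write tensor products of objects by juxtaposition. A *vertex* is an isometry
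$$Y:X\to XWX,\qquad X\neq0,$$
in one of two situations.

* *Unshaded* [J2]: $\mathcal C$ is a unitary tensor category and $W=\mathbf 1$.
* *Shaded* [J1]: $\mathcal C$ is the analogous 2-category with two colours of regions, $X$ joins the two colours, and $W$ is simple and goes in the opposite direction. For an irreducible subfactor planar algebra, $X$ is the strand, $W=\bar X$, and $Y$ is Jones's normalised 2-box.

Put $X_n=X(WX)^{n-1}$ for $n\geq1$. Let $Y_i:X_n\to X_{n+1}$ apply $Y$ to the $i$-th copy of $X$. Let $\mathcal D(m,n)\subset\operatorname{Hom}(X_m,X_n)$ be the span of the composites of the $Y_i$ and $Y_i^*$. Call $Y$ *full* if $\mathcal D(m,n)=\operatorname{Hom}(X_m,X_n)$ for all $m,n$.

A *$\mathcal D$-module* $V=(V_n)_{n\ge1}$ is a \*-representation of the category $\mathcal D$ on Hilbert spaces. Module maps are required to be uniformly bounded. Jones's construction, recalled in §2, turns $V$ into a unitary representation $\pi_V$ of $F$. We write $\pi_Z$ when $V_n=\operatorname{Hom}(Z,X_n)$. If $V$ is an affine (annular) module, then $\pi_V$ extends to Jones's central extension $\widetilde T$ of $T$.

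Let $L_n:X\to X(WX)^n$ and $R_n:X\to(XW)^nX$ be the *combs*, obtained by applying $Y$ $n$ times to the leftmost, respectively rightmost, strand. Fix standard solutions $r:\mathbf 1\to X\bar X$ and $\bar r:\mathbf 1\to\bar XX$ of the conjugate equations. Define $\hat L_n:\bar XX\to(WX)^n$ and $\hat R_n:X\bar X\to(XW)^n$ by
$$L_n=(1_X\otimes\hat L_n)(r\otimes1_X),\qquad R_n=(\hat R_n\otimes1_X)(1_X\otimes\bar r).$$
Call $Y$ *ergodic* if $\sum_{n=1}^N\hat L_n^*\hat L_n$ and $\sum_{n=1}^N\hat R_n^*\hat R_n$ are invertible for some $N$.

### New results

**Theorem A.** *Suppose that $X$ is simple or that $Y$ is ergodic. For all $\mathcal D$-modules $V,V'$,*
$$\operatorname{Hom}_F(\pi_V,\pi_{V'})=\operatorname{Hom}_{\mathcal D}(V,V').$$
*Hence $\pi_V$ is a direct sum of irreducible representations, and it is irreducible exactly when $V$ is. For affine modules, the $\widetilde T$-intertwiners are the $\mathcal D$-module maps that commute with the rotations.*

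*In particular, for every simple $X$ and every $Y$, the Wysiwyg representation generated by $\Omega=1_X$ is irreducible. So is the one generated by the cup $\Psi\in\operatorname{Hom}(\mathbf 1,XX)$ when $X$ is self-dual.*

**Theorem B.** *Let $Y$ be ergodic.*

1. *There is a unitary tensor subcategory $\mathcal C_Y\subset\mathcal C$ (a 2-subcategory in the shaded case) whose morphisms $X_m\to X_n$ are exactly $\mathcal D(m,n)$. Its objects are the summands of sums of words in $X$ and $W$.*
2. *The simple objects of $\mathcal C_Y$ with the colours of $X$ give irreducible, pairwise inequivalent representations of $F$. The irreducible affine modules of $\mathcal C_Y$ give irreducible, pairwise inequivalent representations of $\widetilde T$.*
3. *Let $Y'$ be another ergodic vertex of the same shading type, in any category. If some $\pi_V$ for $Y$ and some $\pi_{V'}$ for $Y'$ have a nonzero intertwiner, then there is a unitary tensor equivalence $\mathcal C_Y\to\mathcal C_{Y'}$ taking $Y$ to $Y'$.*

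For simple $X$, Proposition 4.1 gives a necessary and sufficient condition for the $\pi_Z$ to be irreducible and pairwise inequivalent. The condition can fail even when $Y$ generates the planar algebra (§5). It holds in the two families studied before.

**Corollary.** *In the following two cases, every irreducible rectangular or affine module gives an irreducible representation of $F$ or $\widetilde T$ on the whole Hilbert space, and inequivalent modules give inequivalent representations.*

1. *The quantum $SO(3)$ categories, for all unitary parameters $d>1$. Distinct values of $d$ give inequivalent representations.*
2. *The Temperley–Lieb vertices $Y=a\,r\otimes1_X+b\,1_X\otimes\bar r$, with $ab\ne0$ and loop parameter $\delta>1$. The pair $(\delta,\,a/b)$ is a complete invariant of $\pi_X$.*

Part 1 shows that the $F$-span and the $T$-span of $\Psi$ coincide, which was left open in [J3]. Theorem A and part 2 answer Questions 2 and 3 of [ABC].

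For an interval $J$, let $F_J$ be the subgroup of elements of $F$ supported in $J$.

**Theorem C.** *Let $\mathcal C\ne\mathrm{Hilb}$ be a unitary fusion category. There are an object $X$ and a dense open set of isometries $Y:X\to XX$ which are ergodic, satisfy $\mathcal C_Y\simeq\mathcal C$, and have the following properties.*

1. *The $\pi_Z$, for $Z$ simple, are irreducible and pairwise inequivalent. Each determines $\mathcal C$ in the sense of Theorem B(3). Restriction to $F_{[0,1/2]}\times F_{[1/2,1]}\cong F\times F$ gives the fusion rules:*
$$\pi_Z|_{F\times F}\cong\bigoplus_{Z_1,Z_2\ \mathrm{simple}}\operatorname{Hom}(Z,Z_1Z_2)\otimes(\pi_{Z_1}\boxtimes\pi_{Z_2}).$$
2. *The simple objects of the Drinfeld centre of $\mathcal C$ give irreducible, pairwise inequivalent representations of $\widetilde T$.*
3. *There is $x\in(0,1)$ such that, for every object $Z\neq0$,*
$$\pi_Z(F_{[0,x]})''\subset\pi_Z(F_{[x,1]})'$$
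*is an inclusion of hyperfinite factors of minimal index $d(Z)^2$. Its standard invariant is the one generated by $\bar Z$ in $\mathcal C$.*

*Moreover, every irreducible finite-depth standard invariant of index greater than 1 is realised by an inclusion $\pi_Z(F_{[0,x]})''\subset P$ whose basic construction is $\pi_Z(F_{[x,1]})'$.*

Part 3 is an analogue for $F$ of Wassermann's theorem for loop groups [W], and it covers the Haagerup and extended Haagerup subfactors. Jones announced a toy model that produces subfactors from local algebras [J4]. Here the local algebras are generated by the group alone. We do not construct a conformal field theory, and the discontinuity found in [J2] is unaffected.

The main new tool is a single family of averages in $\mathbb CF$, independent of the category, whose weak limit detects the bottom level of Jones's inductive limit. No skein relations are needed. The use of weak limits goes back to [J3], and our transfer operators are modelled on those of finitely correlated states [FNW].

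## 2. Jones's construction

Write $f\odot f'=f\otimes1_W\otimes f'$. Placing $Y$ at each branching of a binary forest $f$ gives an isometry $\Phi(f)$ in $\mathcal D$. Let $|t|$ be the number of leaves of a tree $t$. We identify trees with partitions of $[0,1]$ into standard dyadic intervals. If $|s|=|t|$, then $s/t\in F$ is the element taking the partition $t$ to $s$.

The Hilbert space $H_V$ is the inductive limit of the $V_{|t|}$. It comes with isometries $\iota_t:V_{|t|}\to H_V$, and
$$\iota_{ft}\,\Phi(f)=\iota_t,\qquad\pi_V(s/t)\,\iota_t=\iota_s .$$
For an affine module, $\widetilde T$ is generated by $F$ and elements $c_t$ such that $\pi_V(c_t)\iota_t$ is $\iota_t$ composed with the unitary rotation of $V_{|t|}$.

Given $g\in F$ and trees $a,b$, choose forests $f,f'$ with $g=(f'a)/(fb)$. Then
$$\iota_a^*\pi_V(g)\iota_b=\Phi(f')^*\Phi(f)=:[a|g|b]\in\mathcal D(|b|,|a|).$$
This morphism does not depend on $V$ or on the choices. We extend the notation linearly to $\mathbb CF$.

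We write $\operatorname{Tr}$ for the spherical trace and $\operatorname{tr}$ for its normalisation. An *injective* morphism is a left-invertible one.

## 3. Proof of Theorem A

### Transfer operators

For objects $P,Q$ and morphisms $x:PX\to QX$ and $y:XP\to XQ$, put
$$\mathcal L(x)=(1_Q\otimes Y)^*(x\otimes1_{WX})(1_P\otimes Y),\qquad
\mathcal R(y)=(Y\otimes1_Q)^*(1_{XW}\otimes y)(Y\otimes1_P).$$
These are contractions of finite-dimensional spaces. So the Cesàro means of their powers converge to idempotents $E_L$ and $E_R$ onto the fixed points. Every statement below about $\mathcal L$ has a mirror image for $\mathcal R$.

With $\lambda_n=\hat L_n^*\hat L_n\in\operatorname{End}(\bar XX)$ we have
$$\mathcal L^n(x)=(1_Q\otimes L_n)^*(x\otimes1)(1_P\otimes L_n)=(1_Q\otimes r^*\otimes1_X)(x\otimes\lambda_n)(1_P\otimes r\otimes1_X).\tag{1}$$
For $x_0=1_X\otimes\bar r^*:X\bar XX\to X$ this reads
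$$\mathcal L^n(x_0)=(r^*\otimes1_X)(1_X\otimes\lambda_n).\tag{2}$$
By Frobenius reciprocity, (2) determines $\lambda_n$ linearly. Hence the Cesàro means of the $\lambda_n$ converge to some $\lambda\geq0$, which is determined by $E_L$. Put $E=\bar XX$ and $K=(1_X\otimes\lambda^{1/2})(r\otimes1_X):X\to XE$. Then
$$E_L(x)=(1_Q\otimes K)^*(x\otimes1_E)(1_P\otimes K).\tag{3}$$

**Lemma 3.1.** *For every vertex, $\bar r^*\lambda\bar r>0$. In particular, $\hat L_n\bar r\neq0$ for some $n\geq1$.*

*Proof.* Every $x:PX\to X$ equals $x_0(z\otimes1_X)$ for a unique $z:P\to X\bar X$, and then $E_L(x)=E_L(x_0)(z\otimes1_X)$. So $E_L$ acts by $z\mapsto ez$ for an idempotent $e\in\operatorname{End}(X\bar X)$. Since $E_L(1_X)=1_X$, we have $e\ne0$, and so $\operatorname{Tr}(e)>0$. By (2),
$$e=(r^*\otimes1_{X\bar X})(1_X\otimes\lambda\otimes1_{\bar X})(1_{X\bar X}\otimes r).$$
Closing the left strand to the left and the right strand to the right gives $\operatorname{Tr}(e)=\bar r^*\lambda\bar r$. ∎

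**Lemma 3.2.** *Suppose that $X$ is simple or that $Y$ is ergodic.*

*(a) There is a faithful $\mathcal L$-invariant state $\varphi_L=\operatorname{Tr}(\rho_L\,\cdot)$ on $\operatorname{End}(X)$. The weighted partial trace $\mathrm{id}\otimes\varphi_L:\operatorname{Hom}(PX,QX)\to\operatorname{Hom}(P,Q)$ is also $\mathcal L$-invariant.*

*(b) If $\mathcal L(x)=x$, then $(x\otimes1)(1_P\otimes f)=(1_Q\otimes f)(x\otimes1)$ for every morphism $f$ of $\mathcal D$.*

*(c) If $Y$ is ergodic, then $E_L(x)=(\mathrm{id}\otimes\varphi_L)(x)\otimes1_X$. Moreover $K=s\otimes1_X$, where $s=(\rho_L^{1/2}\otimes1_{\bar X})r$.*

*Proof.* (a) Any state composed with $E_L$ is invariant. It is faithful if $X$ is simple. If $Y$ is ergodic, (1) gives $c>0$ with $\sum_{n=1}^N\mathcal L^n(a)\geq c\operatorname{Tr}(a)1_X$ for all $a\ge0$, so it is again faithful.

Invariance means that $(\mathrm{id}\otimes\operatorname{Tr}_{WX})(Y\rho_LY^*)=\rho_L$. The second assertion follows by sliding $Y^*$ around the closed strands.

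(b) Put $\Delta=(x\otimes1)(1_P\otimes Y)-(1_Q\otimes Y)x$. Since $\mathcal L(x)=x$, we get $\Delta^*\Delta=\mathcal L(x^*x)-x^*x$. The state $\varphi_L\circ(\operatorname{tr}_P\otimes\mathrm{id})$ is faithful and $\mathcal L$-invariant, so $\Delta=0$. The same applies to $x^*$. Thus $x$ commutes with $Y_1$ and $Y_1^*$. It commutes with the other $Y_i$ and $Y_i^*$ because they act on other strands.

(c) If $x$ is fixed, then $(x\otimes1)(1_P\otimes L_n)=(1_Q\otimes L_n)x$ by (b). The $\hat L_n$ are jointly injective, so we may cancel them:
$$(x\otimes1_E)(1_P\otimes r\otimes1_X)=(1_Q\otimes r\otimes1_X)x.$$
Composing with $1_Q\otimes r^*\otimes1_X$ shows that $x\in\operatorname{Hom}(P,Q)\otimes1_X$. Now (a) gives the formula for $E_L$. Since $E_L$ determines $\lambda$, it follows that $\lambda$ is the transpose of $\rho_L$ tensored with $1_X$. This gives $K$. ∎

### The universal limit

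Let $g_{n,m}\in F$ have as domain tree the tree of $(R_m\otimes1)L_n$, and as range tree the tree of $(1\otimes L_n)R_m$. The first is a left comb with a right comb attached to its leftmost leaf. The second is a right comb with a left comb attached to its rightmost leaf. Put
$$\mu_{N,M}=\frac1{NM}\sum_{n=1}^N\sum_{m=1}^Mg_{n,m}\in\mathbb CF .$$

**Proposition 3.3.** *Suppose that $X$ is simple or that $Y$ is ergodic. There is an invertible $\Theta\in\mathcal D(1,1)$ such that, for all trees $a,b$,*
$$\lim_{M\to\infty}\lim_{N\to\infty}[a|\mu_{N,M}|b]=\Phi(a)\,\Theta\,\Phi(b)^*.$$

*Proof.* Let $k$ be the depth of the leftmost leaf of $b$, and $l$ the depth of the rightmost leaf of $a$. Write $X_{|b|}=XB$ and $X_{|a|}=AX$. Then
$$\Phi(b)=(1_X\otimes\beta)L_k,\qquad\Phi(a)=(\alpha\otimes1_X)R_l,$$
where $\beta:(WX)^k\to B$ and $\alpha:(XW)^l\to A$ come from forests.

Attach these forests to the last $k$ and the first $l$ leaves of both trees of $g_{k+n,l+m}$. Put $Q=A(XW)^m$ and $x=(1_A\otimes R_m)\Phi(a):X\to QX$. The new domain and range trees are those of
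$$(x\otimes1)(L_n\otimes1_B)\,\Phi(b)\qquad\text{and}\qquad\big(1_Q\otimes(L_n\otimes1_B)\Phi(b)\big)(1_A\otimes R_m)\,\Phi(a).$$
They refine $b$ and $a$ respectively. Therefore
$$[a|g_{k+n,l+m}|b]=(1_A\otimes R_m)^*(1_Q\otimes\Phi(b))^*(\mathcal L^n(x)\otimes1_B).$$
By Lemma 3.2(b) and (3), the Cesàro limit in $n$ is
$$(1_A\otimes R_m)^*E_L(x)\,\Phi(b)^*=(1_A\otimes\mathcal R^m(K^*))(\Phi(a)\otimes1_E)K\,\Phi(b)^*.$$
By the mirror image of Lemma 3.2(b), the Cesàro limit of this in $m$ is $\Phi(a)\Theta\Phi(b)^*$, where
$$\Theta=E_R(K^*)K.$$
The shifts by $k$ and $l$ do not affect Cesàro limits. Taking $a$ and $b$ trivial shows that $\Theta\in\mathcal D(1,1)$. It remains to prove invertibility.

If $Y$ is ergodic, Lemma 3.2(c) gives $K=s\otimes1_X$ and $E_R(K^*)=1_X\otimes(\varphi_R\otimes\mathrm{id})(K^*)$. Straightening the resulting zigzag gives $\Theta=\rho_L\rho_R$, which is invertible.

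If $X$ is simple, put $y=E_R(K)$. Then $\Theta=y^*K$ is a scalar. By the mirror image of Lemma 3.2(b),
$$\Theta=E_R(y^*K)=y^*E_R(K)=y^*y.$$
The left partial trace over $X$ is $\mathcal R$-invariant, so
$$(\operatorname{Tr}_X\otimes\mathrm{id})(y)=(\operatorname{Tr}_X\otimes\mathrm{id})(K)=\lambda^{1/2}\bar r.$$
This is nonzero by Lemma 3.1. Hence $\Theta>0$. ∎

### Proof of Theorem A

Let $t$ be a tree with $n$ leaves. Let $\mu_{N,M}^t$ be the product of the $n$ commuting rescaled copies of $\mu_{N,M}$ on the intervals of $t$. Let $a^t$ be $t$ with a copy of the tree $a$ attached to each leaf. Then
$$[a^t|\mu^t_{N,M}|a^t]=[a|\mu_{N,M}|a]^{\odot n}.$$
The trees $a^t$ are cofinal and the averages act as contractions. So, in the weak operator topology,
$$\lim_M\lim_N\pi_V(\mu_{N,M}^t)=\iota_t\,\Theta^{\odot n}\,\iota_t^*.\tag{4}$$
The range of this operator is $\iota_tV_n$.

Let $S:H_V\to H_{V'}$ be an intertwiner. By (4), $S$ maps $\iota_tV_n$ into $\iota'_tV'_n$, and $S^*$ maps $\iota'_tV'_n$ into $\iota_tV_n$. Put $S_t=\iota_t'^*S\iota_t$. Then
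$$S\iota_t=\iota'_tS_t,\qquad S^*\iota'_t=\iota_tS_t^*.$$
Since $\pi_V(s/t)\iota_t=\iota_s$, the operator $S_t=S_n$ depends only on $n$. Since $\iota_{ft}\Phi(f)=\iota_t$, both families $(S_n)$ and $(S_n^*)$ intertwine the $Y_i$. So $(S_n)$ is a $\mathcal D$-module map, and it determines $S$. Conversely, every module map induces an intertwiner. It commutes with the $c_t$ exactly when the $S_n$ commute with the rotations.

A vector in $V_n$ generates a submodule whose degree $n$ part is finite-dimensional. Endomorphisms of this submodule are determined in degree $n$, so it is a finite sum of irreducible modules. By Zorn's lemma, $V$ is a direct sum of irreducible modules, and $\pi_V$ decomposes accordingly.

Finally, if $\dim V_n=1$, then (4) puts the rank-one projection $\iota_t\iota_t^*$ in $\pi_V(F)''$. Its range therefore generates an irreducible subrepresentation. This applies to $\Omega$ and $\Psi$. ∎

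**Remark 3.4.** The elements $\mu^t_{N,M}$ do not depend on $Y$. So the proof also applies when $V$ and $V'$ are modules for different vertices $Y$ and $Y'$, each satisfying the hypothesis. It gives maps $S_n$ that intertwine $Y_i$ with $Y'_i$ and $Y_i^*$ with $Y_i'^*$.

## 4. Proof of Theorem B

### Part 1

We must produce units and duals from $Y$ and $Y^*$ without bending any strings. Extend $\mathcal D$ to finite direct sums by using matrices.

*Units.* Take $N$ as in the definition of ergodicity. Put $A=\bigoplus_{n=1}^N(WX)^n$ and $A'=\bigoplus_{n=1}^N(XW)^n$. The combs form columns $L:X\to XA$ and $R:X\to A'X$, and the corresponding $\hat L$ and $\hat R$ are injective. By the conjugate equations,
$$J:=(1_{A'}\otimes L)^*(R\otimes1_A)=(\hat R\otimes1_X)(1_X\otimes\hat L^*).$$
The first expression shows that $J$ lies in $\mathcal D$. So does its Moore–Penrose inverse $J^+$, which is a polynomial in $J^*J$ times $J^*$. The second expression is a surjection followed by an injection, so
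$$J^+=\big(1_X\otimes\hat L(\hat L^*\hat L)^{-1}\big)\big((\hat R^*\hat R)^{-1}\hat R^*\otimes1_X\big).$$
Consequently
$$J^+R=1_X\otimes\hat L(\hat L^*\hat L)^{-1}\bar r,\qquad(J^+)^*L=\hat R(\hat R^*\hat R)^{-1}r\otimes1_X.\tag{5}$$
Both are nonzero. Normalising a nonzero component of each gives isometries $u:\mathbf 1\to(WX)^j$ and $v:\mathbf 1\to(XW)^k$, with $j,k\geq1$, such that $1_X\otimes u$ and $v\otimes1_X$ lie in $\mathcal D$.

Let $\mathcal D^+$ be the linear \*-tensor subcategory generated by $Y,u,v$. Its objects are the alternating words in $X$ and $W$, including empty words. Let $\mathcal C_Y$ be its completion under direct sums and subobjects.

We claim that $\mathcal D^+(X_m,X_n)=\mathcal D(m,n)$. Consider a composite of generators and their adjoints, each tensored with identities.

In the shaded case, the colours force every intermediate word to be some $X_i$. They also force $u$ to occur just to the right of an $X$, and $v$ just to the left of one. So every factor lies in $\mathcal D$.

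In the unshaded case, $vu^*=(1\otimes u^*)(v\otimes1)$ lies in $\mathcal D$. Hence so do $uv^*$, $uu^*$, $vv^*$, $u\otimes1_X$ and $1_X\otimes v$. These account for all remaining factors, including passages through the empty word. This proves the claim.

*Duals.* Apply $L$ to the first strand of $v$, and $R$ to the last strand of $u$. This gives morphisms of $\mathcal C_Y$ of the form
$$c=(L\otimes1)v=(1_X\otimes h)r,\qquad c'=(1\otimes R)u=(h'\otimes1_X)\bar r,$$
where $h=(\hat L\otimes1)(1_{\bar X}\otimes v)$ and $h'=(1\otimes\hat R)(u\otimes1_{\bar X})$ are injective morphisms of $\mathcal C$.

The zigzag $(c'^*\otimes1)(1\otimes c)=hh'^*$ lies in $\mathcal C_Y$. So its range, which is the range of $h$, is an object of $\mathcal C_Y$. Also
$$c''=\big(((hh'^*)^+)^*\otimes1_X\big)c'=((h^+)^*\otimes1_X)\bar r$$
lies in $\mathcal C_Y$. The pair $(c,c'')$ is $(r,\bar r)$ transported along $h$, so it solves the conjugate equations. Thus $X$ has a dual in $\mathcal C_Y$.

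In the shaded case, bending down the first strand of $u$ and the last strand of $v$ gives nonzero morphisms out of $\bar W$. They are injective because $W$ is simple. The same argument then gives a dual for $W$. Tensor products, sums and summands of dualisable objects are dualisable, so $\mathcal C_Y$ is rigid. ∎

### Part 2

Every simple object $Z$ of $\mathcal C_Y$ with the colours of $X$ occurs in some $X_n$; for the unit, use $u$. By part 1, the modules $\operatorname{Hom}_{\mathcal C_Y}(Z,X_n)$ are irreducible and pairwise inequivalent. Theorem A gives the statement about $F$.

For $\widetilde T$, it suffices to show that $\mathcal D$ and the rotations generate all affine morphisms between the objects $(XW)^n$, $n\geq1$. Indeed, every object of the affine category is isomorphic to a summand of a sum of these.

Cut the annulus along a radius. The affine morphisms are then spanned by those given by $f:Z(XW)^m\to(XW)^nZ$, with a simple strand $Z$ running around the annulus. Embed $Z$ and $\bar Z$ in positive powers of $XW$. Such a morphism is a composite of rotations and three rectangular steps: create $\bar ZZ$, apply $f$, and annihilate $Z\bar Z$. Each step leaves at least one block $XW$ untouched. After rotating that block to the end, the step has the form $a\otimes1_W$, with $a$ in $\mathcal D$ by part 1. ∎

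### Part 3

Replace the intertwiner by the partial isometry in its polar decomposition. By Remark 3.4, after passing to nonzero submodules we may assume that $V=V'$, with $Y_i$ and $Y_i'$ acting by the same operators.

We claim that if $0\ne a\in\mathcal D(m,n)$, then some $a\odot1$ acts nontrivially on $V$. By rigidity of $\mathcal C_Y$ there is $c:\mathbf 1\to(XW)^{m+j}$ in $\mathcal C_Y$ with $(a\otimes1)c\neq0$. Choose $k$ with $V_k\ne0$. Then $c\otimes1_{X_k}$ lies in $\mathcal D$, and $(a\otimes1)(c\otimes1_{X_k})$ is a nonzero multiple of an isometry. So it does not vanish on $V_k$, which proves the claim.

The claim also holds for $Y'$. Hence a linear combination of words in the $Y_i,Y_i^*$ vanishes exactly when the same expression in the $Y'_i,Y_i'^*$ vanishes. We obtain a \*-isomorphism $\mathcal D\to\mathcal D'$ compatible with $\odot$. Using the same $N$ for both vertices, it matches the morphisms (5). Use corresponding components to define $u$ and $v$ for both.

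A relation among $Y,u,v$ holds exactly when it holds after adding identity strands on both sides. We can add them so that its source and target have the form $X_m$ and $X_n$. By the proof of part 1, it then becomes a relation in $\mathcal D$, given by the same formula for both vertices. So the isomorphism extends to $\mathcal D^+$, and hence to $\mathcal C_Y$. ∎

### The criterion for simple $X$

Say that $Y$ *generates* if every $\operatorname{Hom}(X_m,X_n)$ is spanned by planar diagrams in $Y$ and $Y^*$, with oriented strings labelled $X$ and $W$.

**Proposition 4.1.** *For simple $X$, the following are equivalent.*

*(i) The $\pi_Z$, for $Z$ a simple summand of some $X_n$, are irreducible and pairwise inequivalent.*

*(ii) $Y$ is full.*

*(iii) $Y$ is ergodic and generates.*

*Proof.* The equivalence of (i) and (ii) follows from Theorem A and the finite-dimensional double commutant theorem.

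Assume (iii). A simple object has a unique solution of the conjugate equations, up to a unitary and rescaling. So $\mathcal C_Y$ contains standard solutions for $X$ and $W$. The value of a planar diagram does not depend on the choice of standard solutions. Hence every such diagram lies in $\mathcal C_Y$, and (ii) follows.

Assume (ii). Clearly $Y$ generates. The mirror image of Lemma 3.1 gives an isometry $v:\mathbf 1\to(XW)^k$ with $k\ge1$, and $v\otimes1_X$ lies in $\mathcal D$. If $\mathcal L(x)=x$, then Lemma 3.2(b) gives
$$x=(1_Q\otimes v^*\otimes1_X)(x\otimes1)(1_P\otimes v\otimes1_X)\in\operatorname{Hom}(P,Q)\otimes1_X.$$
Thus $E_L(x)=(\mathrm{id}\otimes\operatorname{tr})(x)\otimes1_X$ for all $x$, and $\lambda=d(X)^{-1}1$. So some Cesàro mean of the $\lambda_n$ is invertible. The same holds on the right, so $Y$ is ergodic. ∎

## 5. Examples

### Proof of the Corollary

(1) In a quantum $SO(3)$ category, $Y$ is rotation invariant. Hence $\hat L_1=Y^*$, and $\hat L_2$ is the H-shaped diagram. Let $e$ be the projection onto the cup. The relation of [MPS], in the form given in [A, Lemma 2], is
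$$\hat L_2=e+\frac{d-2}{d-1}\,YY^*-\frac1{d-1}\,(1-e-YY^*).$$
So $\hat L_1$ and $\hat L_2$ are jointly injective. By symmetry $Y$ is ergodic.

The cup equals the oriented diagram $\hat L_2\bar r$, so it lies in $\mathcal C_Y$, by the proof of Proposition 4.1. Therefore $\mathcal C_Y=\mathcal C$. Now apply Theorem B.

(2) Here $\hat L_1=a1+b\,\bar r\bar r^*$ is nonzero on the Jones–Wenzl projection. By Lemma 3.1, some $\hat L_n$ is nonzero on $\bar r$. Since $\operatorname{End}(\bar XX)\cong\mathbb C^2$, these are jointly injective. By symmetry $Y$ is ergodic.

The diagrams
$$\hat L_1\bar r=(a+b\delta)\bar r:\mathbf 1\to WX,\qquad\hat R_1r=(b+a\delta)r:\mathbf 1\to XW$$
lie in $\mathcal C_Y$. They do not both vanish, because $\delta>1$. So $W$ is dual to $X$ in $\mathcal C_Y$. Hence $\mathcal C_Y$ contains $r$ and $\bar r$ and is the whole Temperley–Lieb category. Theorem B(2) now applies.

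An equivalence as in Theorem B(3) preserves $\delta$ and multiplies $r$ and $\bar r$ by phases. These phases are equal by the conjugate equations, so $a/b$ is preserved. Conversely, $\delta$ and $a/b$ determine $Y$ up to a phase $z$. Multiplication by $z^n$ on $V_n$ intertwines the representations for $Y$ and $zY$. ∎

### Sharpness

*Generation does not imply irreducibility.* Take the free product of a Temperley–Lieb category, with generator $A$ of dimension greater than 1, and the Fibonacci category, with generator $B$. Let $X=ABA$, and let $Y$ be the Fibonacci vertex flanked by three $A$-strings. It generates one of the trivalent ABA categories of [MPS]. Every element of $\mathcal D(1,3)$ has the form $1_A\otimes y$, but the cup of $X$ tensored with $1_X$ does not. So $\Omega$ generates a proper submodule, and $\pi_X$ is reducible.

*The hypothesis of Theorem A cannot be dropped.* In Hilb, let $X=U\oplus U'$ with $U\cong U'\cong\mathbb C^2$, and let $Y$ be a unitary from $X$ onto $U\otimes U'$. Left children then lie in $U$ and right children in $U'$. If $\Phi(s)^*\Phi(t)\ne0$, the leaves of $s$ and $t$ have the same left–right pattern. A left leaf followed by a right leaf is always a caret, so cancelling carets inductively gives $s=t$. Thus every unit vector of $V_1$ generates the regular representation of $F$, which has no irreducible subrepresentation.

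## 6. Every fusion category occurs

Let $\mathcal C\neq\mathrm{Hilb}$ be a unitary fusion category, and let $m$ be at least as large as every fusion coefficient. Put
$$X=\mathbf 1\oplus X_0,\qquad X_0=\bigoplus_{Z\ne\mathbf 1\ \mathrm{simple}}Z^{\oplus m}.$$
Let $e:\mathbf 1\to X$ be the inclusion and $p=ee^*$.

**Proposition 6.1.** *For a dense open set of isometries $Y:X\to XX$, the vertex $Y$ is full and $\hat L_2,\hat R_2$ are invertible.*

*Proof.* The isometries form a nonempty product of complex Stiefel manifolds, which is a connected real-analytic manifold. Consider three conditions:

(i) $\hat L_2$ is invertible;

(ii) the morphisms $(a\otimes b)Yc$, with $a,b,c\in\operatorname{End}(X)$, span $\operatorname{Hom}(X,XX)$;

(iii) $\mathcal D(1,1)=\operatorname{End}(X)$.

Each is a maximal rank condition. So each holds on an open set, which is dense if it is nonempty. Conditions (i) and (ii) are given by holomorphic polynomials in $Y$, and the isometries are Zariski dense in the complex vector space $\operatorname{Hom}(X,XX)$. For these two conditions, an example therefore need not be an isometry.

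For (i), identify $\bar X$ with $X$ so that $(1\otimes p)r=e\otimes e$. Take $Y=e\otimes1_X+t\,re^*$ with $t>0$. Expanding $L_2=(Y\otimes1)Y$ gives
$$\hat L_2=(p+t)\otimes1+t\,r(e\otimes e)^*+t^2\,1\otimes p.$$
Thus $\hat L_2\big((p+t)^{-1}\otimes1\big)\to1$ as $t\to0$, and (i) holds for small $t$. The mirror image handles $\hat R_2$.

For (ii), regard $\operatorname{Hom}(X,XX)$ as a module over $\operatorname{End}(X)^{\otimes2}\otimes\operatorname{End}(X)^{\mathrm{op}}$. Its irreducible constituents are indexed by triples of simple objects, and their multiplicities are the fusion coefficients. By the choice of $m$, no multiplicity exceeds the dimension of its constituent. So the module has a cyclic vector.

For (iii), choose a positive $h\in\operatorname{End}(X_0)$ whose eigenvalues, over all matrix blocks, are distinct and lie in $(0,1)$. Choose a unitary $w\in\operatorname{End}(X_0)$ such that no block of $w^*h^2w$ has a zero entry in an eigenbasis of $h$. Then $h$ and $w^*h^2w$ generate $\operatorname{End}(X_0)$. Put $y=wh$ and
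$$Y=(e\otimes e)e^*+y\otimes e+e\otimes(1_{X_0}-h^2)^{1/2}.$$
This is an isometry. The morphism $(Y\otimes1)Y-(1\otimes Y)Y$ kills $e$. Its component from $X_0$ to $X_0\otimes e\otimes e$ is the invertible element $y^2-y$. So its support is $1-p$, and $p\in\mathcal D(1,1)$.

For $a\in\operatorname{End}(X_0)$ we have $Y^*(a\otimes p)Y=y^*ay$. Taking $a=1-p$ and then $a=h^2$ shows that $\mathcal D(1,1)$ contains $h^2$ and $hw^*h^2wh$. This proves (iii).

Conditions (ii) and (iii) together give $\mathcal D(1,2)=\operatorname{Hom}(X,XX)$. Every simple object occurs in $X$, so $1_{X^n}=\sum_iw_iw_i^*$ with $w_i:X\to X^n$. Writing $f:X\to X^{n+1}$ as $\sum_i(w_i\otimes1)(w_i^*\otimes1)f$ shows inductively that $\mathcal D(1,n)=\operatorname{Hom}(X,X^n)$. Writing $f:X^n\to X^k$ as $\sum_i(fw_i)w_i^*$ then shows that $Y$ is full. ∎

Fix such a $Y$ from now on. It is ergodic, and $\mathcal C_Y\simeq\mathcal C$.

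Theorem C(1) follows from Theorem B and the natural decomposition
$$\operatorname{Hom}(Z,X^aX^b)\cong\bigoplus_{Z_1,Z_2}\operatorname{Hom}(Z,Z_1Z_2)\otimes\operatorname{Hom}(Z_1,X^a)\otimes\operatorname{Hom}(Z_2,X^b).$$

Affine modules of $\mathcal C$ are equivalent to representations of its tube algebra [GJ]. For a unitary fusion category, the irreducible ones correspond bijectively to the simple objects of the Drinfeld centre [I, M]. So Theorem B(2) gives Theorem C(2).

## 7. Jones–Wassermann subfactors

We prove Theorem C(3). Write $\pi=\pi_Z$, acting on $H$.

### Local operators

Let $J$ be an interval with dyadic endpoints. Let $\sigma,\tau$ be partitions of $J$ into standard dyadic intervals, and let $f:X^{|\sigma|}\to X^{|\tau|}$. Define the *local operator* $f_{\tau\sigma}$ on $H$ as follows. Represent a vector at a tree that refines $\sigma$ over $J$. On the strands over $J$, apply the adjoint of the refining forest and then $f$. Read the result at the tree that equals $\tau$ over $J$ and is unchanged elsewhere.

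This operator is well defined and has norm at most $\|f\|$. It can be rewritten using any finer partitions. Local operators over intervals with disjoint interiors commute.

**Lemma 7.1.** *The local operators over $J$ generate $\pi(F_J)''$.*

*Proof.* For $g\in F_J$, the operator $\pi(g)$ is the strong limit of $1_{g\sigma,\sigma}$ as $\sigma$ is refined.

For the converse, conjugate by an element of $F$ so that $J$ is a standard dyadic interval. Repeat the proof of (4), averaging only on the intervals of $\sigma$. This shows that $(\Theta^{\otimes|\sigma|})_{\sigma\sigma}$ lies in $\pi(F_J)''$, and hence so does its range projection $1_{\sigma\sigma}$.

If $|\tau|=|\sigma|$, then $1_{\tau\sigma}=\pi(g)1_{\sigma\sigma}$ for some $g\in F_J$. If $\tau$ splits the $i$-th interval of $\sigma$, then $(Y_i)_{\tau\sigma}=1_{\sigma\sigma}$. Since $Y$ is full, sums, products and adjoints of these give all local operators. ∎

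### Long combs are almost cups

Since $\lambda_2$ is invertible, $\lambda_2\geq\varepsilon\lambda$ for some $0<\varepsilon<1$. By (1), $\mathcal L^2=\varepsilon E_L+(1-\varepsilon)\mathcal L'$, where $\mathcal L'$ is again compression by an isometry. So $\mathcal L^2$ has norm at most $1-\varepsilon$ on the invariant subspace $\ker E_L$. Hence $\mathcal L^n\to E_L$, and $\lambda_n\to\lambda$ by (2).

Take polar decompositions of $\hat L_n$ and $\hat R_n$ and use Lemma 3.2(c). For large $n$ we obtain isometries $w_n:\bar XX\to X^n$ and $w'_n:X\bar X\to X^n$ with
$$\|L_n-(1_X\otimes w_n)(s\otimes1_X)\|\to0,\qquad\|R_n-(w'_n\otimes1_X)(1_X\otimes s')\|\to0,$$
where $s'=(1_{\bar X}\otimes\rho_R^{1/2})\bar r$.

Put $B=X\bar X$ and $c=(1_X\otimes s'\otimes1_{\bar X})s:\mathbf 1\to BB$. The object $B$ contains every simple object. We have $c=(h\otimes1_B)r_B$, where $r_B$ is the standard cup of $B$, and $h\in\operatorname{End}(B)$ is positive and invertible with $\operatorname{Tr}(h^2)=1$.

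Choose $n_j,m_j\geq1$ so large that the isometry
$$G_j=(w'_{m_j}\otimes1_X\otimes w_{n_j})(c\otimes1_X)$$
is within $2^{-j}$ of $(R_{m_j}\otimes1)L_{n_j}$. Let $x$ have binary digits
$$0^{n_1}1^{m_1}0^{n_2}1^{m_2}\cdots.$$
This choice does not depend on $Z$. Put $\mathcal A_-=\pi(F_{[0,x]})''$ and $\mathcal A_+=\pi(F_{[x,1]})''$.

Let $I_j\ni x$ be the standard dyadic interval given by the first $2j$ runs of digits. Since $x$ is not dyadic, Lemma 7.1 shows that $\mathcal A_-$ and $\mathcal A_+$ are generated by the local operators to the left and to the right of the $I_j$.

### Reduction to a model

Let $H_j\subset H$ be the closed span of the levels at trees having $I_j$ as a leaf. These subspaces increase and have dense union. The inclusion $H_{j-1}\subset H_j$ applies $(R_{m_j}\otimes1)L_{n_j}$ to the strand at $I_{j-1}$. Applying $G_j$ instead gives an isometry $\gamma_j:H_{j-1}\to H_j$ within $2^{-j}$ of the inclusion. So the limits
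$$\kappa_j=\lim_{k\to\infty}\gamma_k\cdots\gamma_{j+1}:H_j\to H$$
exist in norm. Each $\kappa_j$ is an isometry within $2^{-j}$ of the inclusion, and $\kappa_{j-1}=\kappa_j\gamma_j$. Hence their ranges increase and have dense union. Moreover $\kappa_j$ commutes with the local operators outside $I_j$.

At the smallest tree having $I_j$ as a leaf, let $q_j^-\in\mathcal A_-$ and $q_j^+\in\mathcal A_+$ be the local projections onto the ranges of
$$w'_{m_1}\otimes\dots\otimes w'_{m_j}\qquad\text{and}\qquad w_{n_j}\otimes\dots\otimes w_{n_1}.$$
These ranges are copies of $B^j$ and $(\bar XX)^j$. The projections $q_j^\pm$ decrease to projections $q^\pm\in\mathcal A_\pm$. By the form of the $G_k$,
$$q^\pm\kappa_j=\kappa_jq_j^\pm.$$
Every simple object occurs in $B^j$ and in $(\bar XX)^j$. So the local operators on the corresponding side, applied to $q_j^\pm H_j$, span a dense subspace of $H_j$. It follows that $q^\pm$ has central support 1 in $\mathcal A_\pm$.

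Since $X(\bar XX)^j=B^jX$, the maps $\kappa_j$ identify $q^-q^+H$ with
$$H^0=\varinjlim\operatorname{Hom}(Z,B^jB^jX),$$
where the connecting maps insert $c$ between the two copies of $B^j$.

On $H^0$, the algebra $q^-\mathcal A_-q^-$ is generated by the algebras $\operatorname{End}(B^j)$ on the leftmost strands. The algebra $q^+\mathcal A_+q^+$ is generated by the algebras $\operatorname{End}((\bar XX)^j)$ on the rightmost strands. Equivalently, it is generated by the algebras $\operatorname{End}(B^jX)$, because these two sequences interlace.

Frobenius reciprocity rewrites $H^0$ as
$$H^0=\varinjlim\operatorname{Hom}(\bar XB^j,\bar ZB^j),\qquad\xi\mapsto\xi\otimes h,\tag{6}$$
with the trace inner products. The two algebras now act by left multiplication by $1_{\bar Z}\otimes\operatorname{End}(B^j)$ and by right multiplication by $\operatorname{End}(\bar XB^j)$.

### The model

What follows is the usual inductive-limit model of a subfactor, with Ocneanu's compactness argument [EK, HY]. We give the details because our state need not be a trace.

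Let $\varphi=\operatorname{Tr}(h^2\,\cdot)$ on $\operatorname{End}(B)$. For $S\ne0$, let $\mathcal N(S)$ be the weak closure of $\bigcup_j\operatorname{End}(SB^j)$ in the GNS representation of
$$\psi=\operatorname{tr}_S\otimes\varphi\otimes\varphi\otimes\cdots.$$
Here $S$ may also be a 1-morphism of a unitary 2-category having $\mathcal C$ as a corner, provided $SB$ is defined.

**Lemma 7.2.** *We have $(1_S\otimes\mathcal N(S'))'\cap\mathcal N(SS')=\operatorname{End}(S)\otimes1$. In particular, every $\mathcal N(S)$ is a factor.*

*Proof.* First let $S'=\mathbf 1$, and let $a$ lie in the relative commutant. Let $a_j\in\operatorname{End}(SB^j)$ be its $\psi$-preserving conditional expectation, obtained by applying $\varphi$ to the later strands. Then $a_j\to a$ in $\|\cdot\|_\psi$.

Since $a_j$ commutes with $1_S\otimes\operatorname{End}(B^j)$, it is given by a family $\eta^j_U\in\operatorname{End}(SU)$, indexed by the simple objects $U$. Extend this family to all objects by naturality.

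Let $\nu_j(U)$ be the $\varphi^{\otimes j}$-weight of the $U$-isotypic part of $B^j$. Then
$$\nu_{j+1}(U)=\sum_{U',U''}\nu_j(U')\,\nu_1(U'')\,\dim\operatorname{Hom}(U,U'U'')\,\frac{d(U)}{d(U')d(U'')}.$$
There are finitely many simple objects and all $\nu_1(U'')$ are positive. So the $\nu_j(U)$ have a positive lower bound independent of $j\geq1$.

The difference $a_{j+1}-a_j$ commutes with $1_S\otimes\operatorname{End}(B^j)\otimes\operatorname{End}(B)$, which contains the density of $\psi$. Therefore, with normalised trace norms on the right,
$$\|a_{j+1}-a_j\|_\psi^2=\sum_{U,U'}\nu_j(U)\,\nu_1(U')\,\|\eta^{j+1}_{UU'}-\eta^j_U\otimes1_{U'}\|_2^2.$$
The left side tends to 0. The terms with $U=\mathbf 1$ then show that $\|a_{j+1}-\eta^j_{\mathbf 1}\otimes1\|\to0$. Hence $a\in\operatorname{End}(S)\otimes1$.

For general $S'$, the first case gives $a\in\operatorname{End}(SS')$. Since $B$ contains all simple objects, $a\otimes1$ commutes with $1_S\otimes\operatorname{End}(S'U)$ for every object $U$ of $\mathcal C$. Taking $U=\bar S'S'$ shows that it commutes with the Jones projection in $\operatorname{End}(S'\bar S')$. So $a$ equals its normalised partial trace over $S'$, tensored with $1_{S'}$. ∎

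Consider the tower
$$\mathcal N(\mathbf 1)\subset\mathcal N(S)\subset\mathcal N(\bar SS)\subset\mathcal N(S\bar SS)\subset\cdots.\tag{7}$$
The normalised left partial traces are $\psi$-preserving conditional expectations, and they are implemented by the Jones projections of $S$. Since $B$ contains all simple objects, these projections have central support 1 already at level $j=1$. So each finite level $j\ge1$ is a tower of basic constructions, and Pimsner–Popa bases from level 1 serve at every level and in the limit.

Thus (7) is a Jones tower of hyperfinite factors, of index $d(S)^2$. By Lemma 7.2, its standard invariant is the one generated by $S$. The expectations are minimal because the solutions of the conjugate equations are standard.

### End of the proof of Theorem C

Up to normalisation, the GNS space of $\mathcal N(S)$ is $\varinjlim\operatorname{End}(SB^j)$, with the trace inner products and connecting maps $\xi\mapsto\xi\otimes h$. The vector $1_S$ is cyclic for both left and right multiplication. The Tomita operator and its adjoint preserve each finite level, so the modular conjugation is $\xi\mapsto\xi^*$. By Tomita's theorem, the right multiplications generate $\mathcal N(S)'$.

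Take $S=\bar Z\oplus\bar X$, and cut down by $\bar Z$ on the left and by $\bar X$ on the right. This gives the space (6). It shows that the commutant of the right multiplications on $H^0$ is $\mathcal N(\bar Z)$. Since $q^+$ has central support 1 in $\mathcal A_+$, we conclude that
$$\big(q^-\mathcal A_-q^-\subset q^-\mathcal A_+'q^-\big)\ \cong\ \big(\mathcal N(\mathbf 1)\subset\mathcal N(\bar Z)\big).$$
Since $q^-$ has central support 1 in $\mathcal A_-$, the inclusion $\mathcal A_-\subset\mathcal A_+'$ is an amplification of this one. So it is an inclusion of hyperfinite factors with the same index and standard invariant. This proves Theorem C(3).

Finally, an irreducible finite-depth standard invariant of index greater than 1 is generated by a simple 1-morphism $S$. The object $Z=\bar SS$ generates a fusion category $\mathcal C\neq\mathrm{Hilb}$. Apply the construction to $\mathcal C$ and $Z$. By (7), the intermediate factor $\mathcal N(S)$ gives the required standard invariant and has basic construction $\mathcal N(\bar Z)$. Its amplification is the factor $P$. ∎
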